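\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\pf}[1][]{\medskip\noindent\textbf{Proof#1:}\ }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\ }

\begin{document}
\begin{center}{\LARGE Immersions with second fundamental form\\[1mm] bounded in the critical norm}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
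\noindent We consider immersions of closed $m$-manifolds, $m\geq3$, whose second fundamental form $A$ is bounded in $L^m$. We prove compactness up to finitely many bubbles in any codimension, which extends the theorem of Langer and Breuning from $p>m$ to the critical exponent. The main tool is the existence of bi-Lipschitz charts where $\|A\|_{L^m}$ is small. In the second part we show that every immersion is regularly homotopic to one with $|A|\le1$ and volume at most $C\int|A|^m$. As a consequence, the number of diffeomorphism types with $\int|A|^m\le\Lambda$ is finite, and its logarithm is of the exact order $\Lambda\log\Lambda$.
\end{abstract}

\section{Introduction}

J.~Langer \cite{La} proved that closed surfaces in $\R^3$ with bounded area and with second fundamental form $A$ bounded in $L^p$, $p>2$, form a compact family up to reparametrization. After work of K.~Corlette \cite{Co} and S.~Delladio \cite{De}, the theorem was established in all dimensions and codimensions by P.~Breuning \cite{Br}. If $p>m$, then any sequence of immersions $f^i:M^i\to\R^n$ of closed connected $m$-manifolds with bounded volume, bounded $\|A\|_{L^p}$ and a common image point subconverges in $C^1$ after composition with diffeomorphisms. In particular, only finitely many manifolds occur.

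At the scale invariant exponent $p=m$ this convergence fails \cite{La,Li}, and the graph representations behind it are lost. For surfaces there is a substitute, due to T.~Toro \cite{To}, S.~M\"uller and V.~\v Sver\'ak \cite{MS} and F.~H\'elein \cite{He}, which leads to compactness with bubbles and branch points \cite{KL,MoR}. In higher dimensions the closest result is that of D.~Martino and T.~Rivi\`ere \cite{MR}. They obtain bi-Lipschitz charts and a weak closure theorem for even $m\ge4$, assuming a bound on $\sum_{k<m/2}\int|\nabla^kA|^{m/(k+1)}$. They describe the case of an $L^m$-bound alone as open.

This case is the subject of our first theorem. By a \emph{weak immersion} we mean a locally Lipschitz map of class $W^{2,m}_{\rm loc}$ whose induced metric is locally bounded below by a smooth Riemannian metric. Balls $B(x,r)$ are intrinsic, and the constants $c,C,\eps,\eps_0>0$ depend only on $m$ and $n$.

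\begin{theorem}[Compactness theorem at the critical exponent]\label{main}
Let $n>m\ge3$ and $q\in\R^n$. Let $f^i:M^i\to\R^n$ be smooth immersions of closed connected $m$-manifolds with
\[
\int_{M^i}|A^i|^m\le\Lambda,\qquad \vol(M^i)\le\mathcal V,\qquad q\in f^i(M^i).
\]
After passing to a subsequence, there are a closed $m$-manifold $M$, a weak immersion $f:M\to\R^n$, a set $S\subset M$ of at most $C\Lambda$ points, increasing open sets $U^i$ with union $M\setminus S$, and smooth embeddings $\phi^i:U^i\to M^i$ with the following properties.
\begin{itemize}
\item[a)] We have $\sup_{U^i}|f^i\circ\phi^i-f|\to0$ and $f^i\circ\phi^i\rightharpoonup f$ in $W^{2,m}_{\rm loc}(M\setminus S)$. The metrics induced by $f^i\circ\phi^i$ are uniformly equivalent to a fixed smooth metric on $M$.
\item[b)] The volume of $M^i\setminus\phi^i(U^i)$ and the diameters of its components tend to $0$.
\item[c)] We have $\vol(M)=\lim\vol(M^i)$ and $\int_M|A|^m\le\liminf\int_{M^i}|A^i|^m$. If $M\ne\emptyset$, then $q\in f(M)$.
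\item[d)] If there is an $r>0$ with $\|A^i\|_{L^m(B(x,r))}\le\eps$ for all $i$ and $x$, then $S=\emptyset$ and the $\phi^i:M\to M^i$ are diffeomorphisms.
\end{itemize}
\end{theorem}

The limit may be disconnected, and it is empty if the volumes tend to $0$. It is a weak immersion also across $S$, so there are no branch points. The part of $M^i$ that disappears is described in Remark \ref{bubbles}. By Remark \ref{weakdata}, the $f^i$ may themselves be weak immersions. Even in case d) the limit need not be $C^1$, as one sees by mollifying the graph of $z_1\sin\log\log(1/|z|)$ near $z=0$.

The graph representations of \cite{La,Br} are replaced by the following charts. Here $B_r\subset\R^m$ is the Euclidean ball about the origin.

\begin{theorem}[Bi-Lipschitz charts]\label{charts}
Let $n>m\ge2$ and let $f:M\to\R^n$ be a smooth immersion. Suppose that $B(p,R)$ has compact closure and that $\lambda:=\|A\|_{L^m(B(p,R))}\le\eps_0$. Then there is a smooth embedding $\psi:B_{R/500}\to M$ with $\psi(0)=p$ such that $F=f\circ\psi$ satisfies
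\[
(1-C\lambda)|y-z|\le|F(y)-F(z)|\le(1+C\lambda)|y-z|,\qquad \|D^2F\|_{L^m}\le C\lambda .
\]
\end{theorem}

No volume bound is assumed. As a consequence, Toro's theorem on graphs \cite{To} holds in every dimension:

\begin{cor}\label{graphs}
Let $u$ be a real function of class $W^{2,m}_{\rm loc}$ on an open subset of $\R^m$, $m\ge2$, and let $\gamma>0$. Then every point of the graph of $u$ has a neighborhood in the graph which is the image of a ball under a $(1+\gamma)$-bi-Lipschitz map of class $W^{2,m}$.
\end{cor}

Next we turn to finiteness. The integral $\int|A|^m$ controls the Betti numbers \cite{CL}. Finiteness of diffeomorphism types was shown by Q.~Ding and L.~Zhang \cite{DZ} for complete minimal submanifolds with bounded volume growth, and by M.~Anderson and J.~Cheeger \cite{AC} in an intrinsic setting with bounded Ricci curvature. We need no such hypothesis. Up to regular homotopy, the critical bound is as strong as a pointwise one:

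\begin{theorem}[Reduction to bounded curvature]\label{homotopy}
Let $n>m\ge3$. Every smooth immersion $f:M\to\R^n$ of a closed connected $m$-manifold is regularly homotopic to an immersion $F$ with
\[
|A_F|\le1,\qquad |F|\le C,\qquad \vol_F(M)\le C\int_M|A_f|^m .
\]
\end{theorem}

Since $|A_F|\le1$ implies $\int|A_F|^m\le\vol_F(M)$, this bound is optimal up to the constant in every regular homotopy class.

\begin{cor}\label{count}
Let $n>m\ge3$, and consider the immersions of closed connected $m$-manifolds into $\R^n$ with $\int|A|^m\le\Lambda$. Let $N_{\rm diff}(\Lambda)$ be the number of their diffeomorphism types, and $N_{\rm reg}(\Lambda)$ the number of their regular homotopy classes up to diffeomorphisms of the domains. Then
\[
\Lambda^{c\Lambda}\le N_{\rm diff}(\Lambda)\le N_{\rm reg}(\Lambda)\le\Lambda^{C\Lambda}\qquad\text{for }\Lambda\ge C.
\]
\end{cor}

For $p<m$ there is no finiteness, even with bounded volume: inserting $k$ handles of size $t$ into a flat piece adds at most $Ckt^{m-p}$ to $\int|A|^p$. Thus the finiteness statement of \cite{Br} holds precisely for $p\geq m$. We do not determine the best values of the constants.

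To prove Theorem \ref{charts} we construct an almost closed frame and integrate it. This strategy is familiar from \cite{He,HK,MR}. In \cite{MR} the derivative bounds supply the Lorentz space estimates that give control in $L^\infty$. We obtain this control from a theorem of J.~Bourgain and H.~Brezis \cite{BB} instead. The global results come from a decomposition into necks and a remainder. Such decompositions, and the use of $\pi_1(\mathbb S^{m-1})=0$ in them, are known from \cite{AC,DZ,MR}. The new point is that the size of the remainder is linear in $\int|A|^m$. We derive this from an almost subharmonic function. The lower bound in Corollary \ref{count} follows the argument of \cite{BGLM}.

\section{Charts and almost closed forms}

Let $f:M\to\R^n$ be a smooth immersion, $n>m\ge2$. We write $g_0$ for Euclidean metrics, $g=f^*g_0$, and $d$, $\nabla$, $\Gamma$ for the distance, the connection and the Christoffel symbols of $g$. Thus $A=\nabla^2f$. We identify planes with their orthogonal projections. The tangent planes then define a map $P:M\to\R^{n\times n}$ with $|dP|\le C|A|$. A \emph{monomorphism} is an $\R^n$-valued $1$-form that is injective on each tangent space.

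The objects belonging to a second immersion $h$ of $M$ carry the index $h$. The decomposition $\nabla^2h=A_h+dh(\Gamma_h-\Gamma)$ is orthogonal. Hence, if $\frac12g\le g_h\le2g$, then
\begin{equation}\label{christ}
|A_h|+|\Gamma_h-\Gamma|\le C|\nabla^2h| .
\end{equation}
Suppose that the closed $g_h$-ball of radius $2r$ about $x$ is compact, and that the tangent planes of $h$ on it are $\gamma$-close to a fixed plane, $\gamma\le c$. Lifting the radii of a disc, one sees that near $x$ the immersion $h$ is a graph of slope at most $C\gamma$ over a disc of radius $r$ in that plane; compare \cite{La,Br}. We speak of \emph{graph coordinates}.

\begin{defi}
An $r$-chart at $x\in M$ is a smooth embedding $\psi:B_r\to M$ with $\psi(0)=x$ such that $F=f\circ\psi$ satisfies $\frac12|y-z|\le|F(y)-F(z)|\le2|y-z|$ and $\|D^2F\|_{L^m(B_r)}\le1$.
\end{defi}

In such a chart we have $\|\Gamma\|_{L^m}\le C$, and $B(x,t/2)\subset\psi(B_t)\subset B(x,2t)$ for $t\le r$.

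\begin{theorem}[Bourgain--Brezis {\cite[Theorem 5]{BB}}]\label{BB}
For every $1$-form $X\in W^{1,m}(\R^m)$, $m\ge2$, there is a $1$-form $Y$ with $dY=dX$ and $\|Y\|_{L^\infty}+\|DY\|_{L^m}\le C\|DX\|_{L^m}$.
\end{theorem}

\begin{lemma}\label{primitive}
For every smooth $1$-form $\vartheta$ on $\overline B_{2r}$ there is a smooth function $v$ on $B_r$ with
\[
\|\vartheta-dv\|_{L^\infty(B_r)}+\|D(\vartheta-dv)\|_{L^m(B_r)}\le C\|d\vartheta\|_{L^m(B_{2r})}.
\]
\end{lemma}

\pf By scaling let $r=1$. The averaged Poincar\'e operator of \cite[Section 4]{IL} gives a smooth form $X$ on $B_2$ with $dX=d\vartheta$ and $\|X\|_{W^{1,m}}\le C\|d\vartheta\|_{L^m}$. Multiply $X$ by a cutoff function equal to $1$ on $B_1$, and let $Y$ be given by Theorem \ref{BB}. If $Y_t,X_t$ are mollifications and $t$ is small, then $Y'=Y_t+X-X_t$ is smooth, satisfies the same bounds, and has $dY'=dX$. Hence $\vartheta-Y'$ is exact on $B_1$. \qed

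\section{Straightening of the immersions}

In this section we replace $f$ by an almost isometric immersion with pointwise curvature bounds. At first we assume that charts exist. A continuity argument will then remove this assumption.

\begin{prop}\label{straight}
There are constants $K\geq1$ and $\eps_1>0$ with the following property. Let $s$ be a smooth positive function on $M$ with $|ds|\le1/(100K)$. Assume that at every $x$ there is a $Ks(x)$-chart, and that $\lambda(x):=\|A\|_{L^m(B(x,Ks(x)))}\le\eps_1$. Then there is a smooth immersion $h:M\to\R^n$ such that $dh$ is homotopic to $df$ through monomorphisms and
\begin{equation}\label{hest}
\begin{gathered}
|h-f|\le C\lambda s,\qquad |g_h-g|\le C\lambda,\qquad \|\nabla^2h\|_{L^m(B(x,s(x)))}\le C\lambda(x),\\
|\nabla_h^kA_h|\le C_k\lambda s^{-k-1}\quad\text{for all }k\ge0 .
\end{gathered}
\end{equation}
\end{prop}

\pf No constant in the proof depends on $K$. We let $\lambda(x)$ stand for $\|A\|_{L^m(B(x,Rs(x)))}$, where $R$ is enlarged finitely many times, and at the end we take $K$ much larger than $R$. All balls that occur then lie in charts, and $s$ changes on them by a factor of at most $2$. So the Euclidean volume bounds and the Poincar\'e, Sobolev and maximal inequalities are available. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which is $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$.

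\step{Step 1: Averaging the tangent planes.}
For $0<t\le1$ let $P_t(x)$ be the mean of $P$ over $B(x,5s(x))$ with respect to the weight
\[
y\mapsto\chi\Big(\frac{|f(y)-f(x)|}{ts(x)}\Big).
\]
The weight vanishes outside $B(x,4ts(x))$, and its integral is at least $c(ts)^m$. The substitution $y=x+t\xi$ in a chart shows that $P_t(x)$ is smooth on $M\times[0,1]$, with $P_0=P$. Put
\[
a_t(x)=(ts(x))^{-m}\int_{B(x,4ts(x))}|A|,\qquad A^*=\sup_{0<t\le1}a_t .
\]
H\"older's inequality and the maximal inequality give
\begin{equation}\label{max}
a_t\le\frac{C\lambda}{ts},\qquad \|A^*\|_{L^m(B(x,50s(x)))}\le C\lambda(x).
\end{equation}
The derivatives of the normalized weight in $x$ and $t$ have integral zero, and they are bounded by $C(ts)^{-m-1}$ and $Ct^{-1}(ts)^{-m}$ respectively. The Poincar\'e inequality therefore yields $|dP_t|\le Ca_t$ and $|\partial_tP_t|\le Csa_t$. It also shows that the distance from $P_t$ to the Grassmannian is at most $Ctsa_t\le C\lambda$. Let $Q_t$ be the nearest point projection of $P_t$ to the Grassmannian. Denoting $\partial_t$ by a dot, we have
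\begin{equation}\label{Q}
Q_0=P,\qquad |dQ_t|\le Ca_t,\qquad|\dot Q_t|\le Csa_t .
\end{equation}

\step{Step 2: An almost closed frame.}
Define $\R^n$-valued $1$-forms $\theta_t$ by $\dot\theta=\dot Q\theta$ and $\theta_0=df$. Since $Q\dot QQ=0$, the form $Z=(I-Q)\theta$ solves $\dot Z=-Q\dot QZ$, so it vanishes. Hence $Q\dot\theta=0$, and $\theta_t$ maps each tangent space isometrically onto the plane $Q_t$. Differentiating $Q\theta=\theta$ gives
\[
\nabla\theta=\theta\omega+(dQ)\theta,\qquad\text{where }\ \omega=\theta^T\nabla\theta .
\]
As $A$ is normal, $\omega_0=0$. From $\theta^T\dot\theta=0$ we get
\[
\dot\omega=\dot\theta^T\nabla\theta-(\nabla\theta)^T\dot\theta=\theta^T(\dot Q\,dQ-dQ\,\dot Q)\theta .
\]
We integrate in $t$, using (\ref{max}) and (\ref{Q}) in the manner of Hedberg \cite{Hed}:
\[
|\omega_1|\le C\int_0^1sa_t^2\,dt\le C\int_0^\infty\min\{A^*,\lambda/\tau\}^2\,d\tau\le C\lambda A^* .
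\]
From now on let $\theta=\theta_1$. We have shown that
\begin{equation}\label{theta}
|\nabla\theta|\le CA^*,\qquad|\theta-df|\le CsA^*,\qquad |dQ_1|\le C\lambda/s .
\end{equation}

\step{Step 3: Integration.}
Choose a maximal family of points $x_j$ for which the balls $B(x_j,s_j/4)$ are disjoint, where $s_j=s(x_j)$. The balls $B(x_j,s_j)$ cover $M$, and their multiples by a fixed factor have bounded overlap. Let $\psi_j$ be a chart at $x_j$. Normalizing the functions $\chi(|\psi_j^{-1}|/(4s_j))$, we obtain a partition of unity with $|d\eta_j|+\|\nabla^2\eta_j\|_{L^m}\le C/s_j$.

By (\ref{max}) and (\ref{theta}), the exterior derivative $d\theta$ has $L^m$-norm at most $C\lambda$ on $\psi_j(B_{10s_j})$. We apply Lemma \ref{primitive} to the components of $\theta$ and use $\|\Gamma\|_{L^m}\le C$. This gives smooth maps $h_j:\psi_j(B_{5s_j})\to\R^n$ with
\[
\|dh_j-\theta\|_{L^\infty}+\|\nabla^2h_j\|_{L^m}\le C\lambda .
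\]
The scalar function $w_j=|d(h_j-f)|$ satisfies $\|w_j\|_{L^m}\le C\lambda s_j$ by (\ref{theta}), and $\|dw_j\|_{L^m}\le\|\nabla^2h_j-A\|_{L^m}\le C\lambda$. Hence $\|w_j\|_{L^{2m}}\le C\lambda s_j^{1/2}$. By Morrey's inequality we may add a constant to $h_j$ so that $|h_j-f|\le C\lambda s_j$.

Now set $h=\sum\eta_jh_j=f+\sum\eta_j(h_j-f)$. Then $dh-\theta=\sum\eta_j(dh_j-\theta)+\sum(h_j-f)\,d\eta_j$, and the product rule gives
\begin{equation}\label{h0}
|h-f|\le C\lambda s,\qquad|dh-\theta|\le C\lambda,\qquad\|\nabla^2h\|_{L^m(B(x,s(x)))}\le C\lambda(x).
\end{equation}
These estimates imply all assertions except the second line of (\ref{hest}). The homotopy is $\theta_t$, followed by the segment from $\theta$ to $dh$.

\step{Step 4: Smoothing.}
Color the $x_j$ with at most $C$ colors so that points of the same color are more than $100s_j$ apart. We modify $h$ once for each color. By (\ref{theta}) and (\ref{h0}), there are graph coordinates $z$ at $x_j$ over the disc of radius $10s_j$ in $Q_1(x_j)$. In them,
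\[
h=h(x_j)+z+u(z),\qquad u(0)=0,\qquad |Du|+\|D^2u\|_{L^m}\le C\lambda,
\]
where we used (\ref{christ}). Let $\bar u$ be the mollification of $u$ at scale $s_j$, and replace $u$ by $u+\chi(|z|/(6s_j))(\bar u-u)$. Since $|\nabla^2z|\le|\nabla^2h|$, this preserves (\ref{h0}) with larger constants.

At any single point, the second line of (\ref{hest}) is equivalent to the bounds $|D^ku|\le C_k\lambda s_j^{1-k}$ for $k\ge2$. The function $\bar u$ satisfies them. So after the modification they hold on $B(x_j,s_j)$, and they persist, with larger constants, at each point where they held before. After the last color they hold everywhere. \qed

\pf[ of Theorem \ref{charts}]
Let $M'=B(p,R)$ and $\varrho=R-d(p,\cdot)$. Let $\kappa$ be the supremum of all $\kappa'\le10^{-3}$ such that there is a $\kappa'\varrho(x)$-chart at every $x\in M'$. As $f$ is smooth and $\overline{M'}$ is compact, $\kappa>0$. By smooth approximation of Lipschitz functions \cite{GW}, there is a smooth function $s$ on $M'$ with $\kappa\varrho/3\le Ks\le\kappa\varrho/2$ and $|ds|\le\kappa/K$. Proposition \ref{straight} applies on $M'$ and gives an immersion $h$.

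Fix $x\in M'$ and put $r=2\kappa\varrho(x)\le6Ks(x)$. On $B(x,4r)$ we have $|A_h|\le C\lambda/r$. If $\eps_0$ is small, there are thus graph coordinates $\psi:B_r\to M$ for $h$ with slope at most $C\lambda$. Put $F=f\circ\psi$. By (\ref{hest}) and (\ref{christ}), in these coordinates $|g-g_0|\le C\lambda$ and $\|\Gamma\|_{L^m}\le C\lambda$. Hence $\|D^2F\|_{L^m(B_r)}\le C\lambda$.

For $y\neq z$ in $B_r$, let $L$ be the mean of $DF$ on the convex set $B_r\cap B_{2|y-z|}(y)$, which contains a ball of radius $|y-z|/2$. By the Poincar\'e--Sobolev inequality, the $L^{2m}$-mean of $|DF-L|$ on this set is at most $C\lambda$. It follows that $|L^TL-I|\le C\lambda$ and, by Morrey's inequality, that $|F(y)-F(z)-L(y-z)|\le C\lambda|y-z|$. So $F$ satisfies the asserted estimates on $B_r$.

For small $\eps_0$, we have found a $2\kappa\varrho(x)$-chart at every $x$. This forces $\kappa=10^{-3}$, and the choice $x=p$ gives the theorem. \qed

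\pf[ of Corollary \ref{graphs}]
For the graph of a smooth real function we have $|A|^m\,d\vol\le|D^2u|^m\,dz$, and an intrinsic ball of radius $R$ projects into a Euclidean ball of radius $R$. Choose $R$ so that $\|D^2u\|_{L^m}$ is sufficiently small on the ball of radius $2R$ about the given point, and apply Theorem \ref{charts} to mollifications of $u$. A subsequence of the resulting maps $F$ converges uniformly and weakly in $W^{2,m}$ to a $(1+\gamma)$-bi-Lipschitz map into the graph of $u$. Its image is relatively open by invariance of domain. \qed

\section{Blow-up limits}\label{blow}

From now on $m\ge3$, and $M$ is closed and connected. Let $\mu=|A|^m\vol$ and $\Lambda=\mu(M)$. We fix $\eps\le\min\{\eps_0,\eps_1\}$ so small that for $\lambda\le\eps$ the maps in Theorem \ref{charts} are $R/500$-charts and the first line of (\ref{hest}) implies $\frac12g\le g_h\le2g$. Then $\Lambda>\eps^m$, since otherwise $M$ would contain arbitrarily large charts. Define
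\[
\rho(x)=\max\{r:\mu(B(x,r))\le\eps^m\}.
\]
This function is positive and $1$-Lipschitz. As distance spheres have measure zero,
\begin{equation}\label{quantum}
\mu(B(x,\rho(x)))=\eps^m .
\end{equation}
We denote by $\hat d$, $\hat B$ and $\hvol$ the distance, balls and volume of the scale invariant metric $\hat g=\rho^{-2}g$. The function $\log\rho$ is $1$-Lipschitz for $\hat d$, and $B(x,\rho(x)/2)\subset\hat B(x,1)$. By Theorem \ref{charts}, $\hat d$-balls of a fixed small radius are uniformly bi-Lipschitz to Euclidean ones. Thus $c(R)\le\hvol(\hat B(x,R))\le C(R)$ for $R\le1$, and the upper bound holds for all $R$. Fubini's theorem gives
\begin{equation}\label{fubini}
\int_M\mu(\hat B(x,R))\,d\hvol(x)\le C(R)\Lambda .
\end{equation}

Choose a smooth $s$ with $\rho/3000\le Ks\le\rho/1000$ and $|ds|\le1/(100K)$, and let $h$ be given by Proposition \ref{straight}. In (\ref{hest}) we have $\lambda(x)^m\le\min\{\eps^m,\mu(\hat B(x,1))\}$. Together with (\ref{christ}) and (\ref{fubini}), this yields
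\begin{equation}\label{fh}
|f-h|\le C\rho,\qquad\tfrac12g\le g_h\le2g,\qquad\int_M|\nabla_h^2f|^m\le C\Lambda .
\end{equation}
Using a partition of unity in graph coordinates for $h$, we also choose a smooth function $\tilde\rho$ with $\rho/2\le\tilde\rho\le2\rho$ and $|\nabla_h^k\tilde\rho|\le C_k\rho^{1-k}$. The metric $\tilde g=\tilde\rho^{-2}g_h$ is uniformly equivalent to $\hat g$. It has \emph{bounded geometry}: its curvature, each covariant derivative of the curvature, and the inverse of its injectivity radius are bounded by constants depending only on $m$, $n$ and the order of the derivative.

Now consider a sequence of such immersions with base points $x^i$. Rescale and translate so that $\rho^i(x^i)=1$ and $f^i(x^i)=0$. By the Cheeger--Gromov theorem \cite[Theorem 2.3]{Ha}, a subsequence of $(M^i,\tilde g^i,x^i)$ converges smoothly to a complete connected manifold $N$, by means of embeddings $\phi^i$ of an exhaustion of $N$. We pull back by $\phi^i$ and pass to a further subsequence. Then $h^i\to h$ locally smoothly and $\rho^i\to\rho>0$ locally uniformly. By the local form of (\ref{fh}), the maps $f^i$ converge to a weak immersion, weakly in $W^{2,m}_{\rm loc}$ and locally uniformly. We call these data a \emph{blow-up limit}.

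For a Lipschitz function $\zeta$ with compact support, define the scale invariant quantity
\[
\F(\zeta)=\int\rho^{1-m}\langle d\rho,d\zeta\rangle\,d\vol .
\]
It is linear in $\zeta$ and satisfies $|\F(\zeta)|\le\int|d\zeta|_{\hat g}\,d\hvol$.

\begin{lemma}[Flat limits]\label{flat}
Suppose that $\mu^i(\hat B(x^i,R))\to0$ for every $R$. Then $g^i\to g:=g_h$ locally uniformly, and $h$ is a local isometry into an $m$-plane, which we identify with $\R^m$. Moreover:
\begin{itemize}
\item[a)] If $\zeta^i\to\zeta$ uniformly, with bounded Lipschitz constants and supports in a fixed compact subset of $N$, then $\F^i(\zeta^i)\to\F(\zeta)$.
\item[b)] We have $\F(\zeta)\ge0$ for all $\zeta\ge0$.
\item[c)] If $\F(\zeta)=0$ for all $\zeta\ge0$, then $h$ is a diffeomorphism onto $\R^m\setminus\{p\}$ for some $p$, and $\rho=|h-p|$.
\end{itemize}
\end{lemma}

\pf The first assertion follows from (\ref{hest}). The function $\rho$ is $1$-Lipschitz, and $\rho^{-2}g$ is complete. Let $y\in N$. The closed ball $\overline B(y,r)$ is therefore compact for $r<\rho(y)$. It is not compact for $r>\rho(y)$, since otherwise (\ref{quantum}) would contradict the assumption. Using the exponential map, we see that $h$ maps $B(y,\rho(y))$ isometrically onto a Euclidean ball.

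If $\rho\ge\gamma>0$ on $B(y,\rho(y))$, then $\overline B(y,\rho(y)+\gamma/2)$ would be compact. So there are points $y_k\in B(y,\rho(y))$ with $\rho(y_k)\to0$, and we may assume that $h(y_k)\to p$. The Lipschitz property gives
\begin{equation}\label{touch}
\rho\le|h-p|\quad\text{on }B(y,\rho(y)),\qquad\text{with equality at }y .
\end{equation}
In particular $|d\rho|=1$ almost everywhere. As $|d\rho^i|_{g^i}\le1$, the weak convergence $d\rho^i\rightharpoonup d\rho$ is strong in $L^2_{\rm loc}$. This proves a).

By (\ref{touch}), the function $w=\rho^{2-m}$ is touched from below at each point by a harmonic function $|h-p|^{2-m}$. So $w$ is subharmonic. Since $(m-2)\F(\zeta)=\langle\Delta w,\zeta\rangle$, we obtain b).

In case c), $w$ is harmonic. By the strong maximum principle, $\rho=|h-p|$ near $y$, and by analyticity this holds on all of $N$. Then $h:N\to\R^m\setminus\{p\}$ is a local isometry for the complete metrics $\rho^{-2}g$ and $|z-p|^{-2}g_0$, hence a covering. As $m\ge3$, it is a diffeomorphism. \qed

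\section{Decomposition into necks}

We keep the notation of Section \ref{blow} and put $E(x)=\mu(\hat B(x,30))^{1/m}$. A small constant $\delta=\delta(m,n)$ and constants $C_k$ will be fixed in the proof of Lemma \ref{chains}, with $C_0\delta\le\frac1{10}$.

\begin{defi}
A neck is a smooth embedding $\Psi:\{z\in\R^m:a\le|z|\le b\}\to M$ such that, with $E=E(\Psi(z))$,
\begin{equation}\label{neck}
E\le\delta,\quad\Big|\frac{\rho\circ\Psi}{|z|}-1\Big|\le\frac1{10},\quad|\Psi^*g-g_0|\le C_0E,\quad|D^k(h\circ\Psi)|\le C_kE|z|^{1-k}\ \ (k\ge2).
\end{equation}
Its length is $\log(b/a)$, and the depth of $\Psi(z)$ is $\min\{\log(|z|/a),\log(b/|z|)\}$.
\end{defi}

The aim of this section is the following estimate.

\begin{theorem}\label{decomp}
There are at most $C\Lambda$ disjoint necks, each of length at least $10$, whose complement has $\hat g$-volume at most $C\Lambda$.
\end{theorem}

We call $x$ a \emph{neck point} if it has a neighborhood $V_x$ with a diffeomorphism
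\[
\varphi_x=O_x\circ h:V_x\to\{\rho(x)/100<|z|<100\rho(x)\}
\]
such that $\big||\varphi_x|/\rho-1\big|<\delta$ and $|\varphi_x^*g_0-g|<\delta$. Here $O_x$ is required to be the orthogonal projection onto the affine tangent plane of $h$ at $x$, followed by an isometry onto $\R^m$. For small $\delta$ we have $V_x\subset\hat B(x,7)$. A maximum point of $\rho$ is not a neck point. For $T\subset M$ let $T(R)=\{\hat d(\cdot,T)\le R\}$.

\begin{lemma}\label{chains}
Suppose that every $x\notin T$ is a neck point with $E(x)\le\delta$. Then there are at most $C\,\hvol(T(200))$ disjoint necks of length at least $10$ which avoid $T$, cover $M\setminus T(200)$, and have their boundaries in $T(150)$.
\end{lemma}

\pf \textbf{Step 1: A neck through a given point.}
Let $x_0\notin T(200)$. Choose successively $x_{k+1}\in V_{x_k}$ for $k\ge0$, and $x_{k-1}\in V_{x_k}$ for $k\le0$, such that $r_k:=\rho(x_k)=2^kr_0$. In each direction we stop before the first point that lies in $T(10)$. Since $M$ is compact, this gives a finite chain $x_k$, $k_-\le k\le k_+$, with $x_{k_\pm}\in T(17)$.

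Write $V_k,\varphi_k$ for $V_{x_k},\varphi_{x_k}$, and let $W_k=\{r_k/8<|\varphi_k|<8r_k\}$. Consecutive sets $W_k$ intersect. On the connected set $W_k$, the values of $\rho$ stay in a range whose preimage in $V_{k\pm1}$ is relatively compact in $V_{k\pm1}$. Hence $W_k\subset V_{k\pm1}$.

Put $E_k=\mu(\hat B(x_k,20))^{1/m}$. Then $E_k\le E\le\delta$ on $V_k\cup V_{k+1}$. By (\ref{hest}), the tangent planes of $h$ on this set differ by at most $CE_k$. So, after scaling by $r_k$, the map $h\circ\varphi_k^{-1}$ is $C_jE_k$-close in $C^j$ to an affine isometric embedding, for every $j$. Likewise $\varphi_{k+1}\circ\varphi_k^{-1}$ is $C_jE_k$-close on $\varphi_k(W_k)$ to a Euclidean isometry.

Going upwards from $k_-$, we compose the $\varphi_k$ with isometries so that all transition maps $\tau_k=\varphi_{k+1}\circ\varphi_k^{-1}$ are close to the identity in this sense. Let $p_k$ be the new center of the annulus $\varphi_k(V_k)$, with $p_{k_-}=0$. Both $|\varphi_k-p_k|$ and $|\varphi_k-p_{k+1}|$ agree with $\rho$ up to $C\delta r_k$ on the whole sphere $|\varphi_k-p_k|=r_k$. Therefore $|p_{k+1}-p_k|\le C\delta r_k$, and summation gives $|p_k|\le C\delta r_k$.

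Let $\beta:[1,2]\to[0,1]$ be smooth, equal to $0$ near $1$ and to $1$ near $2$. For $k_-\le k<k_+$ and $r_k\le|z|\le r_{k+1}$ define
\[
\Psi(z)=\varphi_{k+1}^{-1}\big(\beta z+(1-\beta)\tau_k(z)\big),\qquad\beta=\beta(|z|/r_k).
\]
Near $|z|=r_k$ this equals $\varphi_k^{-1}$, so $\Psi$ is smooth. It satisfies (\ref{neck}) with constants $C_k$ independent of $\delta$, and $\big|\rho\circ\Psi/|z|-1\big|\le C\delta$.

If $\Psi(z)=\Psi(z')$, then $|z|/|z'|$ is $C\delta$-close to $1$. So $z$ and $z'$ lie in one annulus $\{r_k/2\le|z|\le2r_k\}$. There $\varphi_k\circ\Psi$ is $C\delta$-close to the identity in the scaled $C^1$-norm, and therefore injective. The same closeness shows that $x_0$ is in the image of $\Psi$. We now fix $\delta$ small enough for all this. Then $\Psi$ is a neck through $x_0$ which avoids $T$ and has its boundary in $T(25)$.

\step{Step 2: Disjointness.}
In a neck, $\hat g$-lengths agree up to a factor $2$ with lengths in the cylinder metric $|z|^{-2}g_0$. So if a neck avoids $T$ and has its boundary in $T(R)$, then a point $x$ of depth $\ell$ satisfies
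\begin{equation}\label{depth}
\ell/2\le\hat d(x,T)\le2\ell+R .
\end{equation}
In each component $\Omega$ of $M\setminus T(25)$ that is not contained in $T(200)$, pick a point $x_0\notin T(200)$ and take the neck of Step 1. It contains $\Omega$, because $\Omega$ is connected and misses its boundary. By (\ref{depth}), its part of depth at least $60$ avoids $T(25)$ and contains $\Omega\setminus T(200)$. Being connected, this part lies in $\Omega$.

These parts are the required necks. Their lengths exceed $50$, and their boundaries lie in $T(145)$. Each of them contains a subset of $T(200)$ of $\hat g$-volume at least $c$, which bounds their number. \qed

By a \emph{test function} we mean a function $\zeta:M\to[0,1]$ that is $1$-Lipschitz for $\hat d$. We call $x$ \emph{$L$-flat} if $\mu(\hat B(x,L))\le1/L$. This condition becomes stronger as $L$ increases.

\begin{lemma}\label{three}
The following statements hold, with constants independent of the immersion.
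\begin{itemize}
\item[a)] There is an $L_0\geq1$ such that, if $x$ is $L_0$-flat and not a neck point, then $\F(\zeta)\ge1/L_0$ for some test function $\zeta$ supported in $\hat B(x,L_0)$.
\item[b)] For each $\tau>0$ there is an $L$ such that, if $x$ is $L$-flat, then $\F(\zeta)\ge-\tau$ for all test functions supported in $\hat B(x,2)$.
\item[c)] For each $\sigma>0$ there is an $L$ such that, if $\Psi$ is a neck of $L$-flat points whose domain contains $\{e^{-L}r\le|z|\le e^Lr\}$, then
\[
\bigg|\int_{\Psi(\{r<|z|<er\})}\rho^{1-m}\big\langle d\rho,d\log|\Psi^{-1}|\big\rangle\,d\vol-|\mathbb S^{m-1}|\bigg|\le\sigma .
\]
\end{itemize}
\end{lemma}

\pf In each case we suppose that there are counterexamples for $L=i$, or $L_0=i$, and let $i\to\infty$.

a) By Lemma \ref{flat} a) and b), the blow-up limit at $x^i$ has $\F(\zeta)=0$ for all $\zeta\ge0$. By part c) of that lemma and the smooth convergence of $h^i$, the point $x^i$ is a neck point for large $i$. This is a contradiction.

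b) A subsequence of the test functions converges uniformly, and Lemma \ref{flat} a) and b) give a contradiction.

c) Scale so that $r=1$. By (\ref{neck}), $(\Psi^i)^*g^i\to g_0$ locally uniformly on $\R^m\setminus\{0\}$. A subsequence of $\rho^i\circ\Psi^i$ converges to a $1$-Lipschitz function $\rho$. As $\rho\le\frac{11}{10}|z|$, this function tends to $0$ at the origin, so $\rho\le|z|$. If $\rho(z)<|z|$ at some point, then the ball in (\ref{quantum}) about $\Psi^i(z)$ would lie in the image of a fixed compact set, whose $\mu^i$-measure tends to $0$. Hence $\rho=|z|$. By weak convergence of the gradients, the integrals tend to $\int_{1<|z|<e}|z|^{-m}dz=|\mathbb S^{m-1}|$, a contradiction. \qed

\pf[ of Theorem \ref{decomp}]
We shall choose first $L_1\ge2L_0$ and then $L_2\ge\max\{L_1,30,\delta^{-m}\}$, both depending only on $m$ and $n$. Let $T_2$ be the set of points that are not $L_2$-flat. Let $T_1$ be the set of points outside $T_2$ that are not neck points, and put $T=T_1\cup T_2$.

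Take a maximal $2L_0$-separated subset $\{y_1,\dots,y_{J_1}\}$ of $T_1$, with respect to $\hat d$. Let $J_2$ be the largest cardinality of a $1$-separated subset of $T_2$, and let $J=J_1+J_2$. By bounded overlap,
\begin{equation}\label{J}
J_2\le C(L_2)\Lambda,\qquad\hvol(T(R))\le C(R)J,
\end{equation}
where $C(R)$ does not depend on $L_1$ and $L_2$. Lemma \ref{chains} provides at most $C'J$ necks, with $C'$ also independent of $L_1$ and $L_2$. They cover $M\setminus T(200)$. So it suffices to prove $J_1\le CJ_2$.

Choose $L_1\geq 2L_0$ according to Lemma \ref{three} c) with $\sigma=1/(8L_0C')$. Define a function $u$ as follows. In a neck of length greater than $2L_1+2$, let $u=1$ at depth at most $L_1$, let $u=0$ at depth at least $L_1+1$, and let $u$ be affine in the depth in between. Everywhere else let $u=1$. The two ends of such a neck contribute to $\F(u)$ with opposite signs, and each contribution has absolute value within $\sigma$ of $|\mathbb S^{m-1}|$. Hence
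\begin{equation}\label{upper}
\F(u)\le2\sigma C'J=\frac J{4L_0}.
\end{equation}
By (\ref{depth}), $u=1$ on $T(L_0)$, and $u$ is supported in $T(2L_1+200)$.

Let $\zeta_l$ be the test function that Lemma \ref{three} a) assigns to $y_l$. These functions have disjoint supports in $T(L_0)$. So $u_0=u-\sum\zeta_l$ has values in $[0,1]$ and is $3$-Lipschitz for $\hat d$.

Take a maximal $1$-separated set $\{x_j\}$ in $M$ and a $C$-Lipschitz partition of unity $\eta_j$ with supports in $\hat B(x_j,2)$. Each $\eta_ju_0$ is $C$ times a test function. By (\ref{J}), at most $C(L_1)J$ of these products are nonzero. For the at most $J_2$ indices with $x_j\in T_2$ we use $\F(\eta_ju_0)\ge-C$. For the others, Lemma \ref{three} b) allows us to choose $L_2$ so large that $\F(\eta_ju_0)\ge-1/(4L_0C(L_1))$. Together with (\ref{upper}), this gives
\[
\frac{J_1}{L_0}\le\sum_l\F(\zeta_l)=\F(u)-\F(u_0)\le\frac{J_1+J_2}{2L_0}+CJ_2 .
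\]
Thus $J_1\le CJ_2$. \qed

\section{Convergence of the immersions}

\pf[ of Theorem \ref{main}]
\textbf{Step 1: The pieces.}
We apply Theorem \ref{decomp} to each $f^i$, and pass to subsequences without further mention. The number of necks may be assumed constant, and the length of each neck either stays bounded or tends to infinity. We forget the necks of bounded length. Removing the interiors of the others leaves connected pieces $Z_l^i$. We may assume that their number and their incidences with the necks do not depend on $i$.

The $\hat g$-volume of the unit neighborhood of $Z^i_l$ is bounded, and so its $\hat d$-diameter is bounded. Choose $x_l^i\in Z_l^i$ and put $r_l^i=\rho^i(x_l^i)$. Let $N_l$ be the blow-up limit at $x^i_l$, with embeddings $\phi_l^i$ and weak immersion $f_l$.

\step{Step 2: The ends.}
Let $\Psi^i$ be a neck with radii $a^i<b^i$. If its outer sphere bounds $Z_l^i$, then $b^i$ is comparable to $r^i_l$. By (\ref{neck}), the maps $z\mapsto(\phi_l^i)^{-1}\Psi^i(b^iz)$ converge locally smoothly to an embedding of $\{0<|z|\le1\}$ into $N_l$. If the inner sphere bounds $Z^i_l$, we use $\Psi^i(a^iz)$ and obtain an embedding of $\{|z|\ge1\}$. These ends are disjoint. The closure of the rest of $N_l$ is the limit of the $Z_l^i$, and is compact.

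From (\ref{fh}), (\ref{neck}) and (\ref{fubini}) we get
\[
\int|D^2(f^i\circ\Psi^i)|^m\le C\int_{M^i}|\nabla_h^2f^i|^m+C\int_{M^i}E^m\,d\hvol\le C\Lambda .
\]
Hence, in the coordinate $z$ on an end, $f_l$ is Lipschitz, its metric is uniformly equivalent to $g_0$, and $D^2f_l\in L^m$. To each end of the first kind we add the point $z=0$, with $z$ as a smooth coordinate. This gives a smooth manifold $\overline N_l$. A point is removable for the bounded $W^{1,m}$-function $Df_l$. So $f_l$ extends to a weak immersion of $\overline N_l$.

\step{Step 3: The limit.}
Since $B(x,\rho^i(x))$ contains a chart of radius $\rho^i(x)/500$, we have $\rho^i\le C\mathcal V^{1/m}$. Consequently the $r_l^i$, the $b^i$ and the diameters of the $M^i$ are bounded, and $a^i\to0$ for every neck. We may assume that $r_l^i$ and $f^i(x_l^i)$ converge. If $\lim r_l^i>0$, then $Z_l^i$ meets only outer spheres, so $\overline N_l$ is compact.

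Let $M$ be the disjoint union of these $\overline N_l$, and $S$ the set of added points. Let $f$ be given by the $f_l$, with the rescalings and translations undone. There is at most one point of $S$ for each neck. On compact sets, the images of the different $\phi^i_l$ are disjoint for large $i$. Let $U^i$ be the complement of closed coordinate balls about $S$, and let $\phi^i$ be the restriction of the $\phi_l^i$. If the radii of these balls tend to $0$ slowly enough, then a) follows from (\ref{fh}) and Step 2.

For each $t>0$ and large $i$, the set $M^i\setminus\phi^i(U^i)$ is covered by the pieces with $r_l^i\to0$ and the parts $\{|z|\le t\}$ of the necks. The number of these sets is bounded. Their diameters are at most $Ct$, and their volumes at most $Ct^m$. This proves b).

By Rellich's theorem we may assume that $D(f^i\circ\phi^i)\to Df$ boundedly almost everywhere. With b), this gives convergence of the volumes. In coordinates, $|A|^m\,d\vol=|\mathcal L(Df)D^2f|^m\,dz$, where $\mathcal L(Df)$ is a linear map depending continuously on $Df$. The expression inside the norm converges weakly in $L^m_{\rm loc}(M\setminus S)$, which gives lower semicontinuity. If $M\neq\emptyset$, then $f^i(M^i)\to f(M)$ in the Hausdorff distance by a) and b), so $q\in f(M)$. This proves c).

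In case d) we have $\rho^i\ge r$, so all necks have bounded length. There is then only one piece, and $S=\emptyset$. The embeddings $\phi^i$ of the closed manifold $M$ into the connected manifolds $M^i$ are diffeomorphisms. \qed

\begin{rem}\label{bubbles}\rm
Steps 1 and 2 do not use the volume bound, and they describe all bubbles. These are the weak immersions $f_l:\overline N_l\to\R^n$, at most $C\Lambda$ in number, each with finitely many ends that are bi-Lipschitz equivalent to the exterior of a ball. Close these ends by means of the coordinate $z/|z|^2$. Since the neck parametrizations converge smoothly, $M^i$ is for large $i$ obtained from the resulting closed manifolds by one connected sum operation for each neck. In \cite{MR} it is asked how the topology of the limit differs from that of the sequence. This gives the answer in the present setting.
\end{rem}

\begin{rem}\label{weakdata}\rm
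Parts a)--c) remain true if the $f^i$ are weak immersions. The $\phi^i$ are then bi-Lipschitz and of class $W^{2,m}$.

To see this, fix a weak immersion $f$ of a closed manifold. Mollification in charts gives smooth maps $f_t\to f$ in $W^{2,m}$. As $Df$ has vanishing mean oscillation, $Df_t$ is uniformly close to values of $Df$. So the metrics of $f_t$ are uniformly equivalent to a fixed one, the volumes and the integrals $\int|A|^m$ converge, and case d) applies along a sequence $t\to0$. The resulting diffeomorphisms $\phi_t$ are uniformly bi-Lipschitz and, by the chain rule, bounded in $W^{2,m}$. Let $\phi$ be a limit of them. The straightened immersions $h_t\circ\phi_t$ converge smoothly. Hence for small $t$ the map $f\circ\phi$ satisfies (\ref{fh}), with larger constants, relative to $h_t\circ\phi_t$ and $\rho_t\circ\phi_t$.

We do this for each $f^i$ and use the necks of the smooth approximation. The proof above needs no other information about $f^i$ than (\ref{fh}).
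\end{rem}

\section{Regular homotopy classes}

We use the Smale--Hirsch theorem \cite{Hi,EM} for an $m$-manifold and $n>m$ in two forms. First, two immersions are regularly homotopic if their differentials are homotopic through monomorphisms. Second, let $F$ be a smooth map and $\vartheta$ a monomorphism with $dF=\vartheta$ near a closed set $X$. Then $(F,\vartheta)$ can be deformed through such pairs, without change near $X$, into a pair $(F',dF')$.

Given a metric of bounded geometry, we call a map \emph{controlled} if it and each of its covariant derivatives is bounded by a constant depending only on $m$, $n$ and the order of the derivative. For a monomorphism $\vartheta$ we require in addition that $|\vartheta(v)|\ge c|v|$. Quantitative versions of the Smale--Hirsch theorem have been studied in \cite{Gr}. We need only the following soft one.

\begin{lemma}\label{hprinciple}
On a closed manifold of bounded geometry, every controlled monomorphism $\vartheta$ is homotopic to a controlled monomorphism of the form $dF$, with $F$ controlled.
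\end{lemma}

\pf Fix $r\geq c$ so that normal coordinates are uniformly regular on balls of radius $10r$. Take a maximal $r$-separated set, and color it with $k_0\le C$ colors so that points of the same color are more than $10r$ apart. Let $2r=r_0>\dots>r_{k_0}=r$ be equally spaced. Let $X_k(t)$ be the union of the closed $t$-balls about the points of the first $k$ colors. Starting with $F=0$, we arrange by induction on $k$ that $(F,\vartheta)$ is controlled and that $dF=\vartheta$ on $X_k(r_k)$. For $k=k_0$ this is the assertion.

Use normal coordinates at a point of color $k+1$, and put $X=X_k(r_{k+1})\cap\overline B_{3r}$. Then $dF=\vartheta$ on the $2\gamma$-neighborhood of $X$, for a fixed $\gamma>0$. The possible triples $(F,\vartheta,X)$ on $\overline B_{4r}$ form a precompact set, for the $C^\infty$-topology and the Hausdorff distance. Here $X=\emptyset$ is allowed as an isolated point.

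Let $(F_*,\vartheta_*,X_*)$ lie in the closure of this set. Apply the relative Smale--Hirsch theorem and cut off the time parameter of the deformation. We obtain a path $(v_t,\beta_t)$ starting at $0$, supported in $B_{3r}$ and vanishing on the $\gamma$-neighborhood of $X_*$, such that all $\vartheta_*+\beta_t$ are monomorphisms and $d(F_*+v_1)=\vartheta_*+\beta_1$ on $\overline B_{2r}$. Let $\eta$ be a cutoff function in $B_{3r}$ which equals $1$ on $\overline B_{2r}$. For triples close to $(F_*,\vartheta_*,X_*)$ set
\[
F'=F+v_1,\qquad\vartheta'=\vartheta+\beta_1+\eta\big[(dF-\vartheta)-(dF_*-\vartheta_*)\big].
\]
Then $dF'=\vartheta'$ on $X\cup\overline B_{2r}$. Moreover $\vartheta'$ is uniformly injective, and it is homotopic to $\vartheta$ by a homotopy supported in $B_{3r}$. By compactness, finitely many paths $(v_t,\beta_t)$ suffice for all triples, so the new pair is controlled. The modifications at the points of one color have disjoint supports, and this completes the induction. \qed

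\pf[ of Theorem \ref{homotopy}]
The monomorphism $\vartheta=\tilde\rho^{-1}dh$ is homotopic to $df$ and is controlled with respect to $\tilde g$. By Theorem \ref{decomp}, the $\tilde g$-volume outside the necks is at most $C\Lambda$. We now shorten the necks.

In a neck $\Psi$ write $z=e^t\xi$ with $(t,\xi)\in[t_0,t_1]\times\mathbb S^{m-1}$. By (\ref{neck}), $\tilde g$ is equivalent to the cylinder metric $dt^2+d\xi^2$, with bounds on all derivatives. With $H=h\circ\Psi$ we have
\[
\vartheta=\frac{|z|}{\tilde\rho}\,DH(z)\,(\xi\,dt+d\xi).
\]
Let $R(t)$ be the orthonormalization of $DH(e^te_1)$. This is a path in the Stiefel manifold of orthonormal $m$-frames in $\R^n$. By (\ref{neck}) we have $|DH(e^t\xi)-R(t)|\le C\delta$, and we may assume that $\delta$ was chosen so that $C\delta<\frac12$. Convex interpolation on the two unit intervals at the ends of $[t_0,t_1]$ then allows us to assume that on $[t_0+1,t_1-1]$ the metric is $dt^2+d\xi^2$ and $\vartheta=R(t)(\xi\,dt+d\xi)$. This keeps the bounds and the homotopy class.

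Choose a diffeomorphism $\bar t:[t_0+1,t_1-1]\to[0,5]$ with derivative $1$ on the unit intervals at both ends. As $n>m$, the Stiefel manifold has a compact universal cover. So there is a path $\bar R$ on $[0,5]$, with bounded derivatives, which agrees with $R\circ\bar t^{-1}$ on $[0,\frac12]\cup[\frac92,5]$ and is homotopic to it relative to these intervals. Replace the metric by $d\bar t^2+d\xi^2$, and $\vartheta$ by $\bar R(\bar t)(\xi\,d\bar t+d\xi)$. The new form is homotopic to the old one, since convex combinations of $dt$ and $d\bar t$ do not vanish.

After doing this in each of the at most $C\Lambda$ necks, we have a metric of bounded geometry with volume at most $C\Lambda$, and a controlled monomorphism homotopic to $df$. Lemma \ref{hprinciple} gives an immersion $F$ with $|F|+|A_F|\le C$ and $\vol_F(M)\le C\Lambda$. By the Smale--Hirsch theorem it is regularly homotopic to $f$. A dilation by a constant factor finishes the proof. \qed

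\pf[ of Corollary \ref{count}]
\textbf{Step 1: The upper bound.}
We use a quantitative form of the projection argument of \cite{La,Br}. By Theorem \ref{homotopy} it suffices to count immersions $F$ with $|A_F|\le1$, $|F|\le C$ and volume at most $C\Lambda$. Fix a small $r=r(m,n)$ and take a maximal $r$-separated set $x_1,\dots,x_J$, so that $J\le C\Lambda$. We record $J$, the set of pairs $(j,k)$ with $d(x_j,x_k)<10r$, the points $F(x_j)$ up to an error $r^2$, and the tangent planes at the $x_j$ up to an error $r$. The pairs form a graph of bounded degree. So there are at most $\sum_{J\le C\Lambda}J^{CJ}C^J\le\Lambda^{C\Lambda}$ records.

Suppose that $F:M\to\R^n$ and $F':M'\to\R^n$ have the same record. On $B(x_j,100r)$ and $B(x_j',100r)$, both are graphs over the affine tangent plane of $F$ at $x_j$, of height at most $Cr^2$ and slope at most $Cr$. For $x\in B(x_j,2r)$, the affine normal space of $F$ at $x$ thus meets the second graph transversally in exactly one point $F'(\phi(x))$, and $\phi(x)\in B(x_j',3r)$. If also $x\in B(x_k,2r)$, then $d(x_j',x_k')<10r$, and by uniqueness both indices give the same $\phi(x)$.

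So $\phi:M\to M'$ is a smooth map, and $F'\circ\phi=F+\nu$ with a normal field $\nu$ satisfying $|\nu|\le Cr^2$ and $|d\nu|\le Cr$. In particular $\phi$ is a local diffeomorphism, and hence onto. Suppose that $\phi(x)=\phi(y)$, where $x\in B(x_j,2r)$ and $y\in B(x_k,2r)$. Then $d(x_j',x_k')<6r$, so $d(x_j,x_k)<10r$ and $d(x,y)<14r$. As $F+\nu$ is injective on balls of this size, $x=y$. Thus $\phi$ is a diffeomorphism, and $F+t\nu$ is a regular homotopy from $F$ to $F'\circ\phi$.

\step{Step 2: The lower bound.}
Take a closed orientable non-arithmetic hyperbolic $3$-manifold $X$. After passing to a finite cover, $G=\pi_1(X)$ maps onto the free group on two generators \cite{Ag}. Let the first generator act on $\{1,\dots,k\}$ by a fixed $k$-cycle and the second by an arbitrary permutation. The stabilizers of $1$ give $k!$ different subgroups of index $k$ in $G$.

By Mostow rigidity, two isomorphic subgroups of finite index are conjugate in the commensurator of $G$ in the isometry group. By Margulis' theorem \cite{Ma}, the commensurator contains $G$ with finite index $k_0$. So a subgroup of index $k$ has at most $kk_0$ such conjugates, and our subgroups fall into at least $(k-1)!/k_0$ isomorphism classes.

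Let $M_0=X$ if $m=3$, and $M_0=X\times\mathbb S^{m-3}$ otherwise. This manifold is stably parallelizable, so it immerses in $\R^{m+1}\subset\R^n$ \cite{Hi}. Let $\Lambda_0$ be the value of $\int|A|^m$ for one such immersion. The covers defined by the above subgroups are immersed with $\int|A|^m=k\Lambda_0$. Each subgroup is recovered from the fundamental group of the cover, for $m=4$ after dividing by the center. Taking $k=\lfloor\Lambda/\Lambda_0\rfloor$, we obtain $N_{\rm diff}(\Lambda)\ge(k-1)!/k_0\ge\Lambda^{c\Lambda}$ for large $\Lambda$. \qed

\end{document}
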